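\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[centering,text={15.5cm,23cm}]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\renewcommand\AA{\mathbb{A}}
\newcommand\BB{\mathbb{B}}
\newcommand\CC{\mathbb{C}}
\newcommand\FF{\mathbb{F}}
\newcommand\GG{\mathbb{G}}
\newcommand\PP{\mathbb{P}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\kk{\Bbbk}
\newcommand\cA{\mathcal{A}}
\newcommand\cL{\mathcal{L}}
\newcommand\cM{\mathcal{M}}
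\newcommand\cO{\mathcal{O}}
\newcommand\cX{\mathcal{X}}
\newcommand\fm{\mathfrak{m}}
\newcommand\an{\mathrm{an}}
\newcommand\ev{\mathrm{ev}}
\newcommand\Spec{\operatorname{Spec}}
\newcommand\Spf{\operatorname{Spf}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Aff{\operatorname{Aff}}
\newcommand\Def{\operatorname{Def}}

\begin{document}

\title[Gluing infinite chains of logarithmic maps]
{Gluing infinite chains of logarithmic maps, and entire curves on
Calabi--Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that a Calabi--Yau manifold of any dimension over $\CC((t))$ with
a Tyurin degeneration is not hyperbolic in the non-archimedean sense.
After a finite base change, it receives an \'etale analytic map from the
product of $\GG_m$ with a polydisc, so that entire curves fill an open set.
No positivity is required of the components of the central fibre. For a
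degeneration defined over a number field, the same holds for all
$p$-adically nearby fibres, for almost every prime $p$. The entire curves
are obtained by gluing infinitely many logarithmic maps.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The purpose of a gluing theorem is to learn about curves on the general
fibre of a degeneration from curves on the components of its central
fibre. For a central fibre with two components this goes back to Li--Ruan
\cite{LR} and Jun Li \cite{Li}. The theory of punctured maps \cite{ACGS}
allows arbitrary log smooth degenerations, and Gross \cite{Gr} gave a
tropical condition under which a finite collection of punctured maps glues,
together with the number of gluings. See \cite{Ra,HHS} for other gluing and
splitting formulae. These results take the curves on the components as
given. They leave open whether any such curves fit together, and hence
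whether a degeneration forces the general fibre to contain curves of a
particular kind.

This question is most pressing for Calabi--Yau manifolds. Lang \cite{La}
conjectured that a projective manifold not of general type receives a
non-constant morphism from an abelian variety. The generic fibre $X$ of a
degeneration is a variety over a non-archimedean field, and there Lang's
conjecture has an analytic counterpart. Following Javanpeykar and Vezzani
\cite[Def.~2.3]{JV}, a variety $X$ over a complete algebraically closed
non-archimedean field is \emph{Brody hyperbolic} if every analytic map from
a connected algebraic group to $X$ is constant. Lang's conjecture implies
that a Calabi--Yau manifold is never Brody hyperbolic, and
\cite[Conj.~1.1]{JV} predicts that the algebraic and analytic statements are
equivalent. A non-constant analytic map $\GG_m^{\an}\to X^{\an}$ is called
an \emph{entire curve}.

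The literature on non-archimedean entire curves is mostly concerned with
restricting them, see \cite{Ch,JV,Mo}. The familiar sources of such curves
are rational curves and the uniformization of abelian varieties with bad
reduction. Existence results over $\CC$ do not carry over: an elliptic curve
with good reduction contains no entire curve. Here we produce entire curves
directly from a degeneration, without first finding algebraic curves on $X$.

A \emph{Tyurin variety} over an algebraically closed field is a projective
simple normal crossings variety $X_0=V_1\cup V_2$ with two irreducible
components, such that $Z=V_1\cap V_2$ is non-empty and connected and
$K_{V_i}+Z$ is numerically trivial for $i=1,2$. A \emph{Tyurin degeneration}
over $\kk[[t]]$ is a regular, flat, projective $\kk[[t]]$-scheme whose central
fibre is a Tyurin variety. This includes the degenerations of \cite{Ty}, but
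we do not ask that the $V_i$ be Fano, quasi-Fano or rationally connected.
Write $\BB^{m}$ for the open unit polydisc of dimension $m$. Our first result
is:

\begin{theorem}
\label{thm:main}
Let $\kk$ be algebraically closed of characteristic zero, and let $X$ be the
$n$-dimensional generic fibre of a Tyurin degeneration over $\kk[[t]]$. There
are an integer $N\ge 1$ and a Zariski dense set $\Xi\subseteq X_0(\kk)$ with
the following property. For every $x\in\Xi$ there is an \'etale morphism
\[
F:\GG_m^{\an}\times\BB^{n-1}\longrightarrow X_K^{\an},
\qquad K=\kk((t^{1/N})),
\]
whose image contains every point specializing to $x$. If $\kk$ is
uncountable, then $\Xi$ contains the very general points of $V_1$ and $V_2$.
\end{theorem}

Thus $X$ is not Brody hyperbolic, and its entire curves are not confined to
any proper subvariety. The method works in mixed characteristic as well, and
gives entire curves on Calabi--Yau manifolds defined over number fields.

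\begin{theorem}
\label{thm:padic}
Let $\cX\to C$ be a flat projective morphism of relative dimension $n$ from a
smooth variety to a smooth curve, over a number field $E$. Suppose the
geometric fibre over $c\in C(E)$ is a Tyurin variety. Then for all but
finitely many primes $p$, every embedding $E\subseteq\CC_p$, and every
$s\in C(\CC_p)\smallsetminus\{c\}$ in the residue disc of $c$, there is an
\'etale morphism
\[
\GG_m^{\an}\times\BB^{n-1}\longrightarrow \cX_s^{\an}
\]
over $\CC_p$.
\end{theorem}

Residue discs are taken with respect to any fixed integral model of $C$.
Changing the model affects only finitely many primes.

The tropical picture behind both theorems is simple. The dual complex of
$X_0$ is an interval, and the skeleton of $\GG_m^{\an}$ is a line. We fold the
line infinitely often onto the interval. Each fold is realized by a
\emph{cylinder}, that is, a rational curve in one of the $V_i$ meeting $Z$ at
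exactly two points of its domain.

In \S\ref{sec:cylinders} we show that unobstructed cylinders exist on every
projective simple normal crossings log Calabi--Yau pair with non-empty
boundary. The argument is a form of bend and break, close in spirit to that
used by Keel and McKernan \cite{KM} to reduce the number of points in which a
rational curve meets a boundary. Passing from one end of a cylinder to the
other defines a correspondence on $Z$. Correspondences of this kind were
introduced by Voisin \cite{Vo}. Non-archimedean cylinders of finite modulus
are also central to the work of Keel and Yu \cite{KY}.

In \S\ref{sec:chains} we arrange cylinders into infinite chains. Two things
can go wrong. The contact orders may grow so fast that the glued curve is an
annulus of finite modulus. We prevent this by using a commutator of the two
correspondences. Also, the chain may run into the locus where no unobstructed
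cylinder is available, and over a countable field this cannot be avoided by a
very general choice. We use Hrushovski's theorem on Frobenius twists of
correspondences, in the way Fakhruddin \cite{Fa} and Amerik \cite{Am} used it
in algebraic dynamics.

The chains are glued and smoothed in \S\ref{sec:gluing}. As in the work of
Nishinou and Siebert \cite{NS}, we first find a logarithmic lift and then
deform it. The domain is the infinite chain of projective lines familiar from
the Tate curve.

Theorems \ref{thm:main} and \ref{thm:padic} are deduced in
\S\ref{sec:applications}. There we also show that a periodic chain gives an
algebraic curve of genus at most one, provided its multiplier does not have
$1$ as an eigenvalue. For a family over a number field, this can be tested by
a finite calculation modulo one prime. We have not been able to show that
such a chain always exists. Thus we prove the analytic form of Lang's
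conjecture for Tyurin degenerations, but not the algebraic form. We also
prove nothing about degenerations with triple points.

\medskip

\emph{Conventions}: Analytic spaces are rigid analytic spaces. The field
$\kk$ is always algebraically closed, and its characteristic is specified
where it matters. We write $u$ for the standard coordinate on $\PP^1$.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Cylinders}

Let $V$ be a smooth projective variety of dimension $n$ over $\kk$, and let
$D=D_1+\cdots+D_r$ be a simple normal crossings divisor. The pairs
$(\cO(D_i),1)$ define a smooth morphism $V\to[\AA^1/\GG_m]^r$, with relative
tangent bundle $\Theta=T_V(-\log D)$.

Fix effective divisors $\delta=(\delta_1,\ldots,\delta_r)$ on $\PP^1$ supported
in $\{0,\infty\}$, and let $H_\delta\subseteq\Hom(\PP^1,V)$ be the locally
closed subscheme of maps with $f^*D_i=\delta_i$ for all $i$. Such maps are the
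sections of the smooth morphism $\PP^1\times_{[\AA^1/\GG_m]^r}V\to\PP^1$.
Hence the tangent space to $H_\delta$ at $f$ is $H^0(f^*\Theta)$, and
$H_\delta$ is smooth at $f$ if $H^1(f^*\Theta)=0$. The group $\GG_m$ acts on
$H_\delta$ by rescaling $u$, with infinitesimal generator
\[
\rho_f:=df(u\partial_u)\in H^0(f^*\Theta).
\]

\begin{definition}
A \emph{cylinder of type $(a,b)$} in $(V,D)$, for $a,b\ge1$, is a morphism
$f:\PP^1\to V$ with $f^*D=a[0]+b[\infty]$. We call it \emph{free} if
$f^*\Theta$ is a trivial bundle.
\end{definition}

Suppose $D=Z$ is smooth, $f$ is free, and $ab$ is invertible in $\kk$. For
$z\in Z$, the natural map $\Theta|_z\to T_zZ$ is surjective. Its kernel is
spanned by $x\partial_x$, where $x$ is a local equation for $Z$. We have
$\rho_f(0)=a\,x\partial_x$ and $\rho_f(\infty)=-b\,x\partial_x$. So $\rho_f$
vanishes nowhere, and evaluation gives isomorphisms
\begin{equation}
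\label{eq:transport}
T_{f(0)}Z\xleftarrow{\ \sim\ }H^0(f^*\Theta)/\kk\rho_f
\xrightarrow{\ \sim\ }T_{f(\infty)}Z.
\end{equation}
They are induced by the differentials of the evaluation maps
$\ev_0,\ev_\infty:H_\delta\to Z$. We write
$P_f:T_{f(0)}Z\to T_{f(\infty)}Z$ for the resulting isomorphism. It does not
change if $u$ is rescaled.

\subsection{Degenerations}
\label{subsec:degenerations}

For a ring $A$ and $t\in A$, put
\[
\cA_t=\big[\Spec\big(A[x,y]/(xy-t)\big)\big/\GG_m\big],
\]
where $x,y$ have weights $1,-1$. A morphism from an $A$-scheme to $\cA_t$ is a
triple $(\cL,s_1,s_2)$ consisting of a line bundle and sections
$s_1\in\Gamma(\cL)$, $s_2\in\Gamma(\cL^{-1})$ with $s_1s_2=t$. Each of the
open substacks $x\ne0$ and $y\neq0$ is isomorphic to $\Spec A$.

A Tyurin degeneration $\cX$ over $\kk[[t]]$ carries such a triple, with
$\cL=\cO(V_1)$ and $V_i=\{s_i=0\}$. The resulting morphism $\cX\to\cA_t$ is
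smooth. Indeed, along $Z$ the functions $s_1,s_2$ are part of a regular
system of parameters, and away from $Z$ the scheme $\cX$ is smooth over
$\kk[[t]]$. In the language of \cite{ACGS,Gr}, $\cA_t$ is the relative Artin
fan. The relative tangent bundle $\Theta$ of $\cX\to\cA_t$ is the relative
log tangent bundle, and restricting to $x=0$ or $y=0$ gives
$\Theta|_{V_i}=T_{V_i}(-\log Z)$.

The same applies to the family in Theorem \ref{thm:padic} once $V_1,V_2$ are
defined over $E$. Here one replaces $C$ by an affine neighbourhood of $c$ on
which all other fibres are smooth and $c$ is cut out by a function $t$.

\section{Cylinders on log Calabi--Yau pairs}
\label{sec:cylinders}

In this section $\kk$ has characteristic zero, and $(V,D)$ is a projective
simple normal crossings pair with $D\neq0$ and $K_V+D$ numerically trivial.
Degrees of curves are measured by a fixed ample divisor.

\begin{lemma}
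\label{lem:general point}
For each $e$ there is a dense open set $V^\circ\subseteq V\smallsetminus D$
with the following property. Let $f:\PP^1\to V$ be non-constant of degree at
most $e$, with $f^{-1}(D)\subseteq\{0,\infty\}$ and $f(1)\in V^\circ$. Then $f$
is a free cylinder.
\end{lemma}

\begin{proof}
The maps of degree at most $e$ with $f^{-1}(D)\subseteq\{0,\infty\}$ lie in
finitely many components of finitely many $H_\delta$. Stratify these by smooth
varieties, and apply generic smoothness to evaluation at $1$ on each stratum.
We obtain a dense open $V^\circ$ such that $H^0(f^*\Theta)\to\Theta|_{f(1)}$ is
surjective whenever $f(1)\in V^\circ$. Then $f^*\Theta$ is a sum of line
bundles of non-negative degree. Its degree is zero, so it is trivial.

If $f^{-1}(D)$ were contained in a single point $z$, then $df$ would give a
non-zero map $\cO(1)\cong T_{\PP^1}(-z)\to f^*\Theta$. This is impossible, so
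$f$ is a cylinder.
\end{proof}

\begin{theorem}
\label{thm:cylinders}
There is an integer $d\ge2$ such that $(V,D)$ contains a free cylinder of type
$(a,b)$ for all $a,b\ge1$ with $a+b=d$.
\end{theorem}

\begin{proof}
{\bf Step I.} \emph{A minimal family.}
Since $-K_V$ is numerically equivalent to a non-zero effective divisor, $K_V$
is negative on complete intersection curves. So $V$ is uniruled by \cite{MM}.
Let $e$ be the least degree of a dominant family of rational curves, and let
$V^\circ$ be as in Lemma \ref{lem:general point}. Choose $x\in V^\circ$ lying
on a rational curve of degree $e$, but outside the closure of the union of all
rational curves of smaller degree.

Let $P$ be an irreducible component, with reduced structure, of the scheme of
maps $f:\PP^1\to V$ of degree $e$ with $f(\infty)=x$. Put
$d=\deg f^*D=-\deg f^*K_V$ for $f\in P$. By \cite[II.1.7]{Ko},
\[
\dim P\ge\chi\big(f^*T_V(-\infty)\big)=d.
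\]
The connected group $\Aff$ of automorphisms of $\PP^1$ fixing $\infty$ acts
on $P$.

For $f\in P$, the divisor $f^*D$ is the zero locus of a unique monic
polynomial $\Phi(f)$ of degree $d$ in $u$. This polynomial has at least two
distinct roots. Otherwise, after a reparametrization, $f$ would contradict
Lemma \ref{lem:general point}. So $d\ge2$, and we have a morphism
\[
\Phi:P\longrightarrow W,
\]
where $W\subseteq\AA^d$ is the open set of monic polynomials with at least two
distinct roots.

\medskip

{\bf Step II.} \emph{$\Phi$ is proper.}
Let $R$ be a discrete valuation ring over $\kk$ with fraction field $Q$, and
let $f\in P(Q)$ satisfy $\Phi(f)\in W(R)$. We must show $f\in P(R)$, and may
freely replace $R$ by a ring dominating it in a finite extension of $Q$.

Consider the limit of $f$ as a stable map with one marked point $\infty$. Some
non-contracted component of the limit passes through $x$. By the choice of
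$x$ it has degree $e$, so it is the only non-contracted component. A stable
map of genus zero with one marked point and one non-contracted component has
irreducible domain. Hence there is $g\in\Aff(Q)$ with $f\circ g\in P(R)$.

Write $g^{-1}(u)=\alpha u+\beta$. We may assume the roots $r_i$ of $\Phi(f)$
lie in $R$, and some difference $r_i-r_j$ is a unit. Since
$\Phi(f\circ g)\in W(R)$, all the $\alpha r_i+\beta$ also lie in $R$, and some
difference $\alpha(r_k-r_l)$ is a unit. The first of these two differences
shows $\alpha\in R$, and the second then shows that $\alpha$ is a unit. So
$\beta\in R$ as well. Thus $g\in\Aff(R)$ and $f\in P(R)$.

\medskip

{\bf Step III.} \emph{$\Phi$ is surjective.}
If $Y\subseteq P$ were a complete irreducible curve, the morphism
$Y\times\PP^1\to V$ would contract $Y\times\{\infty\}$. By the rigidity lemma
it would factor through $\PP^1$, which is absurd. So the proper morphism
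$\Phi$ is finite. As $\dim P\ge d=\dim W$, it is surjective.

Take $f\in P$ with $\Phi(f)=u^a(u-1)^b$. Reparametrize so that the points
$0,1,\infty$ become $0,\infty,1$. By Lemma \ref{lem:general point}, the result
is a free cylinder of type $(a,b)$.
\end{proof}

\section{Chains of cylinders}
\label{sec:chains}

Let $X_0=V_1\cup V_2$ be a Tyurin variety of dimension $n$ over $\kk$.

\begin{definition}
\label{def:chain}
Let $N\geq 1$ be invertible in $\kk$. A \emph{chain of level $N$} in $X_0$ is a
sequence $(f_j)_{j\in\ZZ}$, together with positive divisors $w_j$ of $N$, such
that:
\begin{enumerate}
\item $f_j$ is a free cylinder of type $(w_{j-1},w_j)$, lying in $(V_1,Z)$ for
$j$ odd and in $(V_2,Z)$ for $j$ even;
\item $f_j(\infty)=f_{j+1}(0)$ for all $j$.
\end{enumerate}
A point $x\in X_0(\kk)$ \emph{lies on} the chain if $x\in f_j(\GG_m)$ for some
$j$. The chain has \emph{period} $r>0$ if $f_{j+r}=f_j$ for all $j$. In this
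case $r$ is even, and the \emph{multiplier} is the automorphism
$P_{f_r}\circ\cdots\circ P_{f_1}$ of $T_{f_1(0)}Z$.
\end{definition}

For the rest of this section $\kk$ has characteristic zero. We first build a
block of four cylinders which begins and ends with the same contact order.

\begin{lemma}
\label{lem:block}
There are integers $b_1,b_2\ge1$, a smooth irreducible variety $\Gamma$ of
dimension $n-1$, and families $f^{(1)},\ldots,f^{(4)}$ of free cylinders
parametrized by $\Gamma$, such that:
\begin{enumerate}
\item they lie in $V_1,V_2,V_1,V_2$ respectively, and have types
\[
(1,b_1),\quad(b_1,b_1b_2),\quad(b_1b_2,b_2),\quad(b_2,1);
\]
\item $f^{(j)}_\gamma(\infty)=f^{(j+1)}_\gamma(0)$ for $j=1,2,3$;
\item the maps $e_-,e_+:\Gamma\to Z$ given by
$e_-(\gamma)=f^{(1)}_\gamma(0)$ and $e_+(\gamma)=f^{(4)}_\gamma(\infty)$ are
\'etale;
\item each $f^{(j)}:\Gamma\times\GG_m\to X_0\smallsetminus Z$ is \'etale.
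\end{enumerate}
\end{lemma}

\begin{proof}
By Theorem \ref{thm:cylinders}, $(V_i,Z)$ contains a free cylinder of type
$(1,b_i)$ for some $b_i$. Freeness is an open condition, so these cylinders
form a smooth scheme of dimension $n$. Choose in it a smooth irreducible
locally closed hypersurface $\Gamma_i$ transverse to the $\GG_m$-orbits. Then
\[
T_f\Gamma_i\oplus\kk\rho_f=H^0(f^*\Theta)\qquad\text{for }f\in\Gamma_i.
\]
By \eqref{eq:transport}, both $\ev_0,\ev_\infty:\Gamma_i\to Z$ are \'etale.
Since $f^*\Theta$ is trivial, the evaluation $\Gamma_i\times\GG_m\to V_i$ is
\'etale too.

Consider the subscheme of
$\Gamma_1\times\Gamma_2\times\Gamma_1\times\Gamma_2$ consisting of
$(g_1,g_2,g_3,g_4)$ with
\[
g_1(\infty)=g_2(0),\qquad g_2(\infty)=g_3(\infty),\qquad g_3(0)=g_4(\infty).
\]
It is an iterated fibre product of \'etale maps to the irreducible variety
$Z$. So it is non-empty and \'etale over each factor. Let $\Gamma$ be a
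connected component, and put
\[
f^{(1)}=g_1(u),\quad f^{(2)}=g_2(u^{b_1}),\quad f^{(3)}=g_3(u^{-b_2}),\quad
f^{(4)}=g_4(u^{-1}).
\]
These are free, because the pull-back of a trivial bundle is trivial, and
(1)--(4) follow.
\end{proof}

Set $N=b_1b_2$. By an \emph{orbit} we mean a sequence $(\gamma_i)_{i\in\ZZ}$
of points of $\Gamma$ with $e_+(\gamma_i)=e_-(\gamma_{i+1})$. An orbit gives a
chain of level $N$, by setting $f_{4i+j}=f^{(j)}_{\gamma_i}$ for $1\le j\le4$.
To find orbits we use the following theorem of Hrushovski \cite{Hr}, in the
form proved in \cite[Thm.~0.1]{Va}.

\begin{theorem}
\label{thm:Hrushovski}
Let $Y,Y'$ be irreducible varieties over $\overline\FF_q$, with $Y$ defined
over $\FF_q$, and let $c_1,c_2:Y'\to Y$ be dominant. For all sufficiently large
$m$ there is a point $y\in Y'(\overline\FF_q)$ with
$c_2(y)=\mathrm{Fr}_q^m(c_1(y))$.
\end{theorem}

Choose a finitely generated subring $A_0\subseteq\kk$ over which $X_0$, $V_i$,
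$Z$, $\Gamma$ and the $f^{(j)}$ are defined. After inverting one element, we
may assume the following. The integer $N$ is invertible in $A_0$. The schemes
$V_i$, $Z$ and $\Gamma$ are smooth over $A_0$ with geometrically irreducible
fibres, and $e_\pm$ are \'etale. On every geometric fibre, $X_0$ is a Tyurin
variety and the $f^{(j)}$ are families of free cylinders satisfying (1)--(4).
We call such an $A_0$ a \emph{good ring of definition}.

\begin{proposition}
\label{prop:chains}
\begin{enumerate}
\item For every homomorphism $A_0\to\overline\FF_p$, the variety
$X_0\otimes_{A_0}\overline\FF_p$ contains a periodic chain of level $N$.
\item The set $\Xi\subseteq X_0(\kk)$ of points lying on a chain of level $N$
is Zariski dense.
\item If $\kk$ is uncountable, $\Xi$ contains the very general points of $V_1$
and $V_2$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The image of $A_0$ is a finite field $\FF_q$. By Theorem
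\ref{thm:Hrushovski} there are $m\geq 1$ and
$\gamma\in\Gamma(\overline\FF_p)$ with
$e_+(\gamma)=\mathrm{Fr}_q^m(e_-(\gamma))$. The maps $e_\pm$ commute with
$\mathrm{Fr}_q$, so $\gamma_i=\mathrm{Fr}_q^{mi}(\gamma)$ is an orbit. It is
periodic since $\gamma$ is defined over a finite field.

(2) Choose a homomorphism $A_0\to\overline\FF_p$ for some $p$. By the
extension theorem for places, it extends to a local homomorphism
$O\to\overline\FF_p$, where $O$ is a valuation ring of $\kk$. Since $\kk$ is
algebraically closed, $O$ is henselian with residue field $\overline\FF_p$.

Take the orbit $(\gamma_i)$ from (1), and lift $\gamma_0$ to
$\tilde\gamma_0\in\Gamma(O)$ by smoothness. As $e_-$ is \'etale, $\gamma_1$ has
a unique lift $\tilde\gamma_1$ with
$e_-(\tilde\gamma_1)=e_+(\tilde\gamma_0)$. Continue in this way, using $e_+$ in
the negative direction. This gives an orbit in
$\Gamma(O)\subseteq\Gamma(\kk)$.

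The same argument applies with $\Gamma$ replaced by any non-empty open subset.
So the points of $\Gamma(\kk)$ which occur in an orbit are Zariski dense. Now
use Lemma \ref{lem:block}(4).

(3) Fix $j\in\{1,2\}$. The sequences $(\gamma_{-m},\ldots,\gamma_m)$ with
$e_+(\gamma_i)=e_-(\gamma_{i+1})$ form a non-empty scheme $\Gamma^{[m]}$,
\'etale over $\Gamma$ via $\gamma_0$. So $f^{(j)}$ induces an \'etale map
$\Gamma^{[m]}\times\GG_m\to V_j$, whose image is open and dense. If $x$ lies in
all these images, the fibres over $x$ form an inverse system of non-empty
finite sets. An element of its limit gives a chain on which $x$ lies.
\end{proof}

\section{Gluing an infinite chain}
\label{sec:gluing}

We treat equal and mixed characteristic together, so $\kk$ now has arbitrary
characteristic.

\begin{notation}
\label{not:gluing}
Let $(A,\fm)$ be a complete noetherian local ring with residue field $\kk$. Let
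$\tau\in\fm$ and $t=\tau^N$. Let $\cX$ be a projective $A$-scheme with a smooth
morphism $\cX\to\cA_t$, given by $(\cL,s_1,s_2)$, and with relative tangent
bundle $\Theta$. Suppose the closed fibre $X_0$ is a Tyurin variety of
dimension $n$ with $V_i=\{s_i=0\}$, and fix a chain $(f_j)$ of level $N$ in
$X_0$.

Finally, let $K$ be a complete non-archimedean field, and $A\to\cO_K$ a local
homomorphism under which $\tau$ has non-zero image. Write $X_K=\cX\otimes_AK$.
This is smooth over $K$, as $\cA_t\otimes_AK=\Spec K$.
\end{notation}

\begin{theorem}
\label{thm:gluing}
In the situation of Notation \ref{not:gluing}, let $x$ lie on the chain. Then
there is an \'etale morphism
$F:\GG_m^{\an}\times\BB^{n-1}\to X_K^{\an}$ whose image contains every point
specializing to $x$.
\end{theorem}

The domain of the glued map and its morphism to $\cA_t$ depend only on the
contact orders, and we construct them first.

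\begin{construction}
\label{const:domain}
Put $\ell_j=N/w_j$. For an artinian local $A$-algebra $A'$ with residue field
$\kk$, let
\[
U_j=\Spec A'[\xi_j,\eta_j]/(\xi_j\eta_j-\tau^{\ell_j}),\qquad j\in\ZZ.
\]
As $\tau$ is nilpotent in $A'$, the open sets $\xi_j\ne0$ and $\eta_j\ne0$ are
disjoint copies of $\GG_m$. Glue $U_{j-1}$ to $U_j$ by the rule
\[
u_j:=\eta_{j-1}=\xi_j^{-1}.
\]
This gives a flat $A'$-scheme $T_{A'}$. Its closed fibre $T_\kk$ is a chain of
projective lines $C_j$, where $C_j$ has coordinate $u_j$. The $j$th node joins
$\infty\in C_j$ to $0\in C_{j+1}$. Passing to the limit over the $A/\fm^m$
gives a formal scheme $T$ over $A$.

The generic fibre of $T$ over $K$ is $\GG_m^{\an}$. To see this, define integers
$h_j$ by $h_0=0$ and $h_{j+1}=h_j+\ell_j$. Since $u_{j+1}=\tau^{\ell_j}u_j$ on
the generic fibre of $U_j$, the function $u=\tau^{-h_j}u_j$ is independent of
$j$. It identifies the generic fibre of $U_j$ with the annulus
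\[
|\tau|^{-h_j}\le|u|\le|\tau|^{-h_{j+1}}.
\]
Every $\ell_j$ is at least $1$, so these annuli form an admissible cover of
$\GG_m^{\an}$. This is where the bound on the contact orders is used.

Next we define $(\cM,\sigma_1,\sigma_2):T_{A'}\to\cA_t$. On $U_j$, let $\cM$ be
trivial and put
\[
(\sigma_1,\sigma_2)=
\begin{cases}
(\eta_j^{w_j},\,\xi_j^{w_j})&j\text{ odd},\\
(\xi_j^{w_j},\,\eta_j^{w_j})&j\text{ even}.
\end{cases}
\]
Then $\sigma_1\sigma_2=\tau^N=t$. On $U_{j-1}\cap U_j$, one of the two sections
is a unit in both charts: $\sigma_2$ if $j$ is odd, and $\sigma_1$ if $j$ is
even. Glue $\cM$ so that this section matches. The other then matches because
$\sigma_1\sigma_2=t$.

The triple $(\cM,\sigma_1,\sigma_2)$ has no non-trivial automorphisms. Indeed,
an automorphism is the identity away from the nodes, and the complement of the
nodes is schematically dense in $T_{A'}$. Call an $A$-morphism
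$\varphi:T_{A'}\to\cX$ \emph{logarithmic} if
$\varphi^*(\cL,s_1,s_2)\cong(\cM,\sigma_1,\sigma_2)$. Thus logarithmic maps
are the same as sections of the smooth morphism of schemes
\begin{equation}
\label{eq:sections}
T_{A'}\times_{\cA_t}\cX\longrightarrow T_{A'},
\end{equation}
whose relative tangent bundle is the pull-back of $\Theta$.
\end{construction}

\begin{proof}[Proof of Theorem \ref{thm:gluing}]
{\bf Step I.} \emph{The logarithmic lift.}
The $f_j$ define a morphism $f:T_\kk\to X_0$. We show that it becomes
logarithmic after rescaling each $f_j$.

Suppose $j$ is odd; for $j$ even exchange the indices $1$ and $2$. On $C_j$,
both $f^*s_1$ and $\sigma_1$ vanish identically, while $f^*s_2$ and $\sigma_2$
both have divisor $w_{j-1}[0]+w_j[\infty]$. So the two triples are uniquely
isomorphic over $C_j$. Trivialize $\cL$ near $f_j(\infty)$, and write
\[
f_j^*s_2=\alpha_j\,\xi_j^{w_j}+\cdots,\qquad
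f_{j+1}^*s_1=\beta_j\,\eta_j^{w_j}+\cdots,
\]
with $\alpha_j,\beta_j\in\kk^\times$. The product $\alpha_j\beta_j$ does not
depend on the trivialization. The isomorphisms over $C_j$ and $C_{j+1}$ agree at
the $j$th node exactly when $\alpha_j\beta_j=1$.

Replacing every $f_j(u)$ by $f_j(\lambda_ju)$ multiplies $\alpha_j\beta_j$ by
$(\lambda_{j+1}/\lambda_j)^{w_j}$. Take $\lambda_0=1$ and solve
\begin{equation}
\label{eq:roots}
(\lambda_{j+1}/\lambda_j)^{w_j}=(\alpha_j\beta_j)^{-1}
\end{equation}
successively in both directions. After this replacement $f$ is logarithmic.

\medskip

{\bf Step II.} \emph{Deformations.}
The bundle $f^*\Theta$ is trivial on each $C_j$. Extending a trivialization
from one component to the next shows that it is trivial on $T_\kk$. The
normalization sequence gives an exact sequence
\[
0\to H^0(T_\kk,\cO)\to\prod_{j\in\ZZ}\kk
\xrightarrow{(c_j)\mapsto(c_j-c_{j+1})}\prod_{j\in\ZZ}\kk
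\to H^1(T_\kk,\cO)\to0.
\]
The middle map is surjective with kernel $\kk$. Hence
\begin{equation}
\label{eq:cohomology}
H^1(T_\kk,f^*\Theta)=0,\qquad
H^0(T_\kk,f^*\Theta)\xrightarrow{\ \sim\ }\Theta|_{f(y)}
\quad\text{for all }y\in T_\kk(\kk).
\end{equation}
The vector fields $u_j\partial_{u_j}$ glue to a logarithmic vector field, given
on $U_j$ by $\eta_j\partial_{\eta_j}-\xi_j\partial_{\xi_j}$. Its image
$\rho\in H^0(T_\kk,f^*\Theta)$ restricts to $\rho_{f_j}$ on $C_j$, and so
vanishes nowhere.

Let $\Def(A')$ be the set of logarithmic maps $T_{A'}\to\cX$ reducing to $f$.
Write $x=f_i(\bar c)$ with $\bar c\in\kk^\times$, lift $\bar c$ to
$c\in A^\times$, and let $o$ be the section $u_i=c$ of $T$. Since $x\notin Z$,
the scheme $\cX$ is smooth over $A$ at $x$, and $\Theta|_x=T_xX_0$. We claim that
evaluation at $o$ is a bijection
\begin{equation}
\label{eq:def}
\Def(A')\xrightarrow{\ \sim\ }
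\{\tilde x\in\cX(A')\mid\tilde x\text{ reduces to }x\}.
\end{equation}

We argue by induction on the length of $A'$. Let $A''\to A'$ be a surjection
whose kernel $I$ is killed by the maximal ideal, and let $\varphi\in\Def(A')$.
Since \eqref{eq:sections} is smooth, the local logarithmic lifts of $\varphi$
form a Zariski torsor under $f^*\Theta\otimes_\kk I$. By \eqref{eq:cohomology}
this torsor is trivial, and the global lifts form a torsor under
$H^0(f^*\Theta)\otimes I$. The lifts of $\varphi(o)$ form a torsor under
$\Theta|_x\otimes I$. By \eqref{eq:cohomology} again, evaluation identifies
these two torsors. This proves the claim.

Thus $\Def$ is pro-represented by
$\widehat\cO_{\cX,x}\cong A[[z_1,\ldots,z_n]]$. Choose the coordinates so that
$dz_n(\rho(o))\neq0$, and put
\[
S=\widehat\cO_{\cX,x}/(z_n)=A[[z_1,\ldots,z_{n-1}]].
\]
Restricting the universal deformation gives a morphism of formal schemes
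\[
\mathfrak F:T\times_A\Spf S\longrightarrow\widehat{\cX},
\]
where $\widehat\cX$ is the $\fm$-adic completion of $\cX$.

\medskip

{\bf Step III.} \emph{The differential.}
The dual of $\Theta$ is the sheaf of relative log differentials. Locally along
$Z$ it is generated by ordinary differentials together with
$d\log s_1=-d\log s_2$. Since $\mathfrak F^*s_1$ and $\mathfrak F^*s_2$ are
locally units times powers of $\xi_j$ or $\eta_j$, pull-back of forms defines a
homomorphism
\[
d\mathfrak F:\mathfrak F^*\Theta^\vee\longrightarrow
\cO\,\frac{du}{u}\oplus\cO\,dz_1\oplus\cdots\oplus\cO\,dz_{n-1},
\]
where $du/u=d\eta_j/\eta_j=-d\xi_j/\xi_j$ on $U_j$.

On the closed fibre $T_\kk$, this is a map between trivial bundles of rank
$n$. It is therefore given by a constant matrix. It is invertible at $o$, because
$\rho(o),\partial_{z_1},\ldots,\partial_{z_{n-1}}$ form a basis of $T_xX_0$. So
it is invertible along all of $T_\kk$, and $d\mathfrak F$ is an isomorphism by
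Nakayama's lemma. For the same reason, $\mathfrak F$ induces an isomorphism of
complete local rings
\begin{equation}
\label{eq:residue disc}
\widehat\cO_{\cX,x}\xrightarrow{\ \sim\ }A[[u_i-c,z_1,\ldots,z_{n-1}]].
\end{equation}

\medskip

{\bf Step IV.} \emph{The generic fibre.}
For $m\ge1$, let
\[
R_m=\cO_K\langle z_1,\ldots,z_{n-1},y_1,\ldots,y_{n-1}\rangle/
(z_k^m-\tau y_k)_{1\le k\le n-1}.
\]
The generic fibres of the $\Spf R_m$ are closed polydiscs which exhaust
$\BB^{n-1}$. There is a natural continuous map $S\to R_m$. Base change of
$\mathfrak F$ along it is a morphism of $\tau$-adic formal schemes locally of
finite presentation over $\cO_K$. Taking generic fibres, and using Construction
\ref{const:domain}, we obtain morphisms compatible as $m$ grows. They define
\[
F:\GG_m^{\an}\times\BB^{n-1}\longrightarrow X_K^{\an}.
\]
On the generic fibre, $d\mathfrak F$ is the ordinary differential of $F$. As
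source and target are smooth, $F$ is \'etale. By \eqref{eq:residue disc}, $F$
maps $\{|u_i-c|<1\}\times\BB^{n-1}$ isomorphically onto the open set of points
specializing to $x$.
\end{proof}

\begin{remark}
For a finite subchain, Step I is an instance of gluing along strata of
codimension one, as in \cite[\S7]{Gr}. The choices of roots in
\eqref{eq:roots} are the source of the product of contact orders in the
degeneration formula.
\end{remark}

\section{Applications to Calabi--Yau manifolds}
\label{sec:applications}

\subsection{Entire curves}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $N$ and $\Xi$ from Proposition \ref{prop:chains}. Let $A=\kk[[\tau]]$ with
$\tau^N=t$, and $K=\kk((\tau))$. By \S\ref{subsec:degenerations}, the base change
of the degeneration to $A$ is as in Notation \ref{not:gluing}. For $x\in\Xi$,
apply Theorem \ref{thm:gluing} to a chain on which $x$ lies.
\end{proof}

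\begin{proof}[Proof of Theorem \ref{thm:padic}]
We may replace $E$ by a finite extension and $C$ by a neighbourhood of $c$.
By \S\ref{subsec:degenerations}, we then have a function $t$ cutting out $c$
and a smooth morphism $\cX\to\cA_t$ over $C$. Apply Lemma \ref{lem:block} to
the fibre over $c$, with $\kk=\overline\QQ$.

After enlarging $E$ again, there is an integer $M$ such that
$A_0=\cO_E[1/M]$ is a good ring of definition. Enlarging $M$, we may assume
that $C$, $c$, $t$, the projective morphism $\cX\to C$ and the smooth morphism
$\cX\to\cA_t$ all extend over $A_0$, compatibly with the chosen model of the
fibre. We may also assume that the model of $C$ is smooth over $A_0$, and that
its completion along the section $c$ is $\Spf A_0[[t]]$.

Let $p\nmid M$ and fix an embedding $E\subseteq\CC_p$. Let $W$ be the ring of
integers in the completion of the maximal unramified extension of
$E\cdot\QQ_p$. Put $A=W[[\tau]]$ with $\tau^N=t$. The base change of $\cX$ to
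$A$ has closed fibre $X_0\otimes_{A_0}\overline\FF_p$. This contains a chain of
level $N$ by Proposition \ref{prop:chains}(1).

A point $s\neq c$ in the residue disc of $c$ corresponds to a value $t(s)$ with
$0<|t(s)|<1$. A choice of $N$th root of $t(s)$ gives a local homomorphism
$A\to\cO_{\CC_p}$, for which $X_{\CC_p}=\cX_s$. Now apply Theorem
\ref{thm:gluing}.
\end{proof}

\begin{example}
Let $n\geq 2$, and let $G,H\in\QQ[x_0,\ldots,x_{n+1}]$ be forms of degrees $n+1$
and $n+2$. Suppose that $\{G=0\}$, $\{x_0=G=0\}$ and $\{x_0=G=H=0\}$ are smooth
complete intersections. Blowing up the divisor $x_0=t=0$ in the pencil
$x_0G+tH=0$ gives, near $t=0$, a family with smooth total space and a Tyurin
fibre. So for almost every prime $p$, the Calabi--Yau hypersurface
$x_0G+pH=0$ contains a $p$-adic open set filled by entire curves. The theorems
apply equally to two-component smoothings constructed as in \cite{KN}, for
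which no equations need be known.
\end{example}

\subsection{Closing up a periodic chain}

It remains to ask when one of the entire curves just constructed is algebraic.

\begin{theorem}
\label{thm:closing}
In the situation of Notation \ref{not:gluing}, suppose the chain has period $r$
and that $1$ is not an eigenvalue of its multiplier. Then there is a
non-constant morphism from a Tate elliptic curve over $K$ to $X_K$.
\end{theorem}

\begin{proof}
We use the notation of the proof of Theorem \ref{thm:gluing}. The right-hand
side of \eqref{eq:roots} is periodic in $j$, so we may choose the ratios
$\lambda_{j+1}/\lambda_j$ periodically. Then $\bar\mu=\lambda_{j+r}/\lambda_j$ is
independent of $j$. Lift it to $\mu\in A^\times$, and let $\theta$ be the
automorphism of $T$ given by
\[
\theta^*\xi_{j+r}=\mu\,\xi_j,\qquad\theta^*\eta_{j+r}=\mu^{-1}\eta_j.
\]
The rescaled map $f$ satisfies $f\circ\theta=f$.

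Both $\theta$ and the scalings $[\lambda]:u_j\mapsto\lambda u_j$ preserve
$(\cM,\sigma_1,\sigma_2)$ up to isomorphism. Hence $\theta$ and the formal group
$\widehat\GG_m$ act on $\Def$. Consider the equation
\begin{equation}
\label{eq:closing}
\varphi\circ\theta=\varphi\circ[\lambda],\qquad
(\varphi,\lambda)\in\Spf S\times_A\widehat\GG_m.
\end{equation}
By \eqref{eq:def}, this is a system of $n$ power series equations in $n$
variables over $A$. It holds at the closed point. Write $S_0$ for the tangent
space to the closed fibre of $\Spf S$, a complement to $\kk\rho$ in
$H^0(f^*\Theta)$. The linearization of \eqref{eq:closing} is
\[
S_0\oplus\kk\longrightarrow H^0(T_\kk,f^*\Theta),\qquad
(v,a)\longmapsto\theta^*v-v-a\rho.
\]

We have $\theta^*\rho=\rho$. By \eqref{eq:transport} and
\eqref{eq:cohomology}, evaluation at the $0$th node identifies
$H^0(f^*\Theta)/\kk\rho$ with $T_{f_1(0)}Z$, and it identifies $\theta^*$ with the
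multiplier. So the linearization is invertible, and \eqref{eq:closing} has a
solution $(\varphi,\lambda)$ over $A$ by Hensel's lemma.

The generic fibre $\varphi_K:\GG_m^{\an}\to X_K^{\an}$ is the restriction of the
\'etale map $F$ to $\GG_m^{\an}\times\{z\}$ for a point $z\in\BB^{n-1}(K)$. In
particular it is non-constant. On $\GG_m^{\an}$, the map $\theta$ is
multiplication by $\mu^{-1}\tau^{-\ell}$, where $\ell=\ell_1+\cdots+\ell_r$. Thus
$\varphi_K$ is invariant under multiplication by $q=\lambda\mu\tau^\ell$, and
$0<|q|<1$. It descends to the Tate curve $\GG_m^{\an}/q^{\ZZ}$, and the resulting
morphism is algebraic by rigid GAGA.
\end{proof}

\begin{corollary}
In the situation of Theorem \ref{thm:padic}, let $M$ and $N$ be as in its proof.
Suppose that for one prime of residue characteristic $p\nmid M$, the reduction
of the fibre over $c$ contains a periodic chain of level $N$ whose multiplier
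does not have $1$ as an eigenvalue. Then the geometric generic fibre of
$\cX\to C$ contains a curve of geometric genus at most one.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:closing} at a point $s$ of the residue disc with $t(s)$
transcendental over $\QQ$. Then $\cX_s$ is the base change of the geometric
generic fibre to $\CC_p$. The existence of a curve of geometric genus at most one
is unaffected by an extension of algebraically closed fields.
\end{proof}

\begin{remark}
Proposition \ref{prop:chains}(1) provides periodic chains modulo almost every
prime, so only the condition on the multiplier is missing. This condition is not
automatic. Suppose $K_{V_i}+Z\sim0$, and let $f$ be a free cylinder of type
$(a,b)$. The log volume form is constant on any basis
$\rho_f,v_2,\ldots,v_n$ of $H^0(f^*\Theta)$. Comparing its values at $0$ and
$\infty$ gives $\det P_f=-a/b$ with respect to the residue form on $Z$. So every
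multiplier has determinant one, and Theorem \ref{thm:closing} never applies when
$n=2$. For $n\ge3$, and $Z$ simply connected with holonomy $\mathrm{SU}(n-1)$, we
expect a suitable chain to exist, but we have no proof.
\end{remark}

\end{document}
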